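\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\title[Free boundary minimal annuli in the three-sphere]{Rotational Symmetry of Embedded Free Boundary Minimal Annuli in Geodesic Balls of the Three-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
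\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We study minimal annuli in a geodesic ball of the round three-sphere which meet the boundary of the ball orthogonally. We prove that every embedded annulus of this kind is a surface of revolution, for every radius $0<R<\pi$. The conformal factor of the annulus solves the elliptic sinh-Gordon equation with a nonlinear Robin condition. For $R<\pi/2$ we treat this condition by the B\"acklund version of the method of images, which Deift and Park, following Bikbaev and Tarasov, used for the NLS equation. For $R>\pi/2$ we use a two-point maximum principle. The result was known for the hemisphere, by Brendle's proof of the Lawson conjecture, and for the Euclidean ball, by work of Parise and Zhu.
\end{abstract}

\maketitle

\section{Introduction}

Free boundary minimal surfaces are the critical points of area among surfaces whose boundary may slide on the wall of a container. In this paper the container is a geodesic ball in the unit sphere $\Sp^3\subset\R^4$, with center $o$ and radius $R$,
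$$
B_R=\{X\in\Sp^3:\ \ip Xo\geq\cos R\},\qquad 0<R<\pi .
$$

\begin{definition}
A \emph{free boundary minimal annulus} in $B_R$ is a minimal immersion $X:\Sigma\to B_R$ of a compact annulus, smooth up to the boundary, such that $X^{-1}(\partial B_R)=\partial\Sigma$ and $X$ meets $\partial B_R$ orthogonally. It is \emph{rotational} if it is invariant under the rotations about a great circle through $o$.
\end{definition}

Is every embedded free boundary minimal annulus in $B_R$ rotational? As $R$ varies, this question connects two well-known problems (see Naff and Zhu \cite{NZ}). For $R=\pi/2$ the annulus doubles to an embedded minimal torus, and the answer is yes by Brendle's proof of the Lawson conjecture \cite{Br}. As $R\to0$, the rescaled balls converge to the Euclidean unit ball, and the question becomes the critical catenoid conjecture of Fraser and Li \cite{FL}, which goes back to Nitsche \cite{Ni}. Fraser and Schoen \cite{FS} proved that conjecture when the first Steklov eigenvalue equals one, and McGrath \cite{Mc} and Kusner and McGrath \cite{KM} proved it under symmetry assumptions. Parise and Zhu \cite{PZ} have recently proved it in general.

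For the remaining radii, the results known to us need additional hypotheses. Inside a hemisphere, Lima and Menezes \cite{LM2} obtain rotational symmetry for annuli immersed by first eigenfunctions, and C.~Lima \cite{Li} obtains it for embedded annuli invariant under the geodesic symmetry about $o$ (see also the account in \cite{DoP}). For $R>\pi/2$, where the ball is no longer convex, rotational examples are studied in \cite{Ol}\cite{Pi}.

We answer the question for all radii.

\begin{theorem}[Embedded annuli]
\label{T:main}
Let $0<R<\pi$. Every embedded free boundary minimal annulus in $B_R$ is rotational.
\end{theorem}

For $R<\pi/2$ this is a consequence of a statement about immersed annuli. We write $|\Sigma|$ for the area and $|\partial\Sigma|$ for the length of the boundary.

\begin{theorem}[Annuli with simple boundary curves]
\label{T:area}
Let $0<R<\pi/2$. Suppose that each of the two boundary curves of a free boundary minimal annulus in $B_R$ is simple, and that
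\begin{equation}
\label{eq:area}
|\Sigma|-\tan(R/2)\,|\partial\Sigma|\leq4\pi .
\end{equation}
Then the annulus is rotational.
\end{theorem}

\begin{remark}
Embeddedness cannot simply be dropped from Theorem \ref{T:main}. Non-rotational immersed examples are constructed in \cite{CFM}, and for the Euclidean ball in \cite{FHM}.
\end{remark}

\begin{remark}
Theorem \ref{T:main} reduces the classification of embedded annuli to an ordinary differential equation. We do not count the rotational annuli in a given ball. Beyond the hemisphere they need not be unique up to congruence \cite{Pi}.
\end{remark}

A linear example explains the method. Let $f$ be harmonic on the cylinder $[0,T]\times(\R/L\Z)$, with the Robin condition $\partial_nf=\sigma f$ at both ends. The method of images reflects a mode $e^{\kappa(x+iy)}$ at either end, at the cost of a rational factor in $\kappa$. Reflecting at both ends must give back the same mode, so the frequency $\kappa>0$ can occur in $f$ only if
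\begin{equation}
\label{eq:linear}
e^{\kappa T}\,\frac{\kappa-\sigma}{\kappa+\sigma}=\pm1 .
\end{equation}
The competition between the exponential and the rational factor leaves very few frequencies.

Deift and Park \cite{DP}, building on Bikbaev and Tarasov \cite{BT}, analyze the NLS equation with a Robin condition by a nonlinear method of images, in which the reflection is combined with a B\"acklund transformation. The boundary condition then becomes a symmetry of the Lax system: a matrix depending on the spectral parameter, followed by complex conjugation, takes eigenfunctions to eigenfunctions. This constrains the spectral data, and the points where the matrix degenerates play a special role (see \cite[Section 4]{DP}).

We apply this idea to the Gauss equation of the annulus. There are now two reflections, and their product has an eigenvalue $e^{H(\lambda)}$ which replaces the left side of \eqref{eq:linear}. The role of the frequencies is taken by the open gaps of a periodic spectral problem along the boundary. That problem is not self-adjoint, but we show that its spectrum is real when the boundary curve is simple. Consequently $\re H$ is a harmonic function on a slit plane, with at most two logarithmic poles and with a quantized flux through each gap. A sum rule and \eqref{eq:area} force these fluxes to vanish, and the maximum principle then allows at most one open gap. This gives enough symmetry to finish the proof.

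Several ingredients come from elsewhere. The reflection matrices are of the type introduced by Sklyanin \cite{Sk}, and Kilian and Smith \cite{KS} used his formalism to prove that free boundary annuli of nonzero constant mean curvature in the Euclidean ball have finite type. What is needed here, and is new, is the bound on the number of gaps. Our sum rule is a relative of Hitchin's formula for the energy of a harmonic torus \cite{Hi}, and we use a polynomial Killing field as in \cite{PS}. The last step of the proof of Theorem \ref{T:area} adapts arguments from \cite{FS}\cite{Mc}. For $R>\pi/2$ we use Brendle's two-point function \cite{Br}. Its boundary term has the favorable sign exactly when $\cos R<0$, so the two methods are complementary.

Section \ref{sec:geom} derives the boundary value problem and shows that embedded annuli with $R<\pi/2$ satisfy \eqref{eq:area}. Section \ref{sec:curve} contains the spectral theory of a boundary curve. The reflections are introduced in Section \ref{sec:refl}, and the gaps are counted in Section \ref{sec:gaps}. Theorems \ref{T:area} and \ref{T:main} are proved in Sections \ref{sec:pf2} and \ref{sec:pf1}.

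\section{The Boundary Value Problem and an Area Estimate}
\label{sec:geom}

Throughout the paper
$$
k=\cos R,\qquad s=\sin R .
$$
We denote by $N$ the unit normal of the annulus, and set $X_0=\ip Xo$, $N_0=\ip No$. The free boundary condition says that the outer unit conormal is
\begin{equation}
\label{eq:eta}
\eta=(kX-o)/s\qquad\text{on }\partial\Sigma .
\end{equation}
Parametrize $\Sigma$ conformally by $\An=[0,T]\times(\R/L\Z)$, with coordinate $w=x+iy$, and put $x_-=0$, $x_+=T$. By \eqref{eq:eta} the boundary curves are lines of curvature. So the coefficient of the Hopf differential, which is holomorphic, is real on $\partial\An$, and hence is a real constant. If it were zero, $X$ would be a covering map of a totally geodesic disk, which is impossible. After a dilation of $w$ and a choice of sign for $N$, the fundamental forms are
\begin{equation}
\label{eq:forms}
\mathrm I=s^2\rho^2(dx^2+dy^2),\qquad \mathrm{II}=s\,(dy^2-dx^2),\qquad\rho=e^\omega .
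\end{equation}
The principal curvatures in the $x$ and $y$ directions are $-\Psi$ and $\Psi$, where $\Psi=1/(s\rho^2)>0$. The boundary has geodesic curvature $k/s$ in $\Sigma$. Together with the Gauss equation this gives
\begin{equation}
\label{eq:bvp}
\Delta\omega=\rho^{-2}-s^2\rho^2\ \text{ in }\An,\qquad
\omega_x=\pm k\rho\ \text{ on }x=x_\pm .
\end{equation}
Here $\Delta=\partial_x^2+\partial_y^2$. The Laplacian of the induced metric is denoted by $\Delta_\Sigma$, so that
\begin{equation}
\label{eq:lap}
\Delta_\Sigma X=-2X,\qquad\Delta_\Sigma N=-2\Psi^2N,\qquad\Delta_\Sigma\log\Psi=2-2\Psi^2 .
\end{equation}

\begin{lemma}
\label{lem:rot}
If $\omega_y\equiv0$, the annulus is rotational.
\end{lemma}

\begin{proof}
By \eqref{eq:forms} and Bonnet's theorem, $X(x,y+t)=g_tX(x,y)$ for a one-parameter subgroup $g_t$ of $SO(4)$. By \eqref{eq:eta} it fixes $o$, and so it acts on $o^\perp\cong\R^3$ by the rotations about an axis.
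\end{proof}

On $x=x_\pm$ write $X=ko+s\gamma_\pm(y)$. The curve $\gamma_\pm$ lies in the unit sphere of $o^\perp$, and has speed $\rho$ and geodesic curvature $\rho^{-2}$. Its length and its total geodesic curvature are
$$
\ell_\pm=\int_0^L\rho(x_\pm,y)\,dy,\qquad\ell^*_\pm=\int_0^L\rho(x_\pm,y)^{-1}\,dy .
$$

\begin{lemma}
\label{lem:convex}
If $\gamma_\pm$ is simple, it meets each great circle at most twice, and
$$
\ell_\pm<2\pi,\qquad\ell^*_\pm<2\pi,\qquad\ell_\pm+\ell^*_\pm>2\pi .
$$
\end{lemma}

\begin{proof}
It is classical that a simple closed spherical curve with nowhere vanishing geodesic curvature is strictly convex and lies in an open hemisphere. The first inequality now follows from Crofton's formula, and the second from the Gauss--Bonnet formula. The third follows from Fenchel's theorem, by which the total curvature $\int(\rho^2+\rho^{-2})^{1/2}dy$ of $\gamma_\pm$ as a space curve is at least $2\pi$.
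\end{proof}

The next result rests on a two-piece property. Such properties originate with Ros \cite{Ro}; for Euclidean balls and for spherical caps see \cite{LM1}\cite{KM}\cite{NZ}. We give a proof which does not require the ball to be convex.

\begin{proposition}
\label{prop:radial}
Let $0<R<\pi$. If the annulus is embedded, then $N_0>0$ in its interior.
\end{proposition}

\begin{proof}
Let $e\perp o$ be a unit vector and let $\varphi=\ip Xe$.

\step{Claim}: The set $\{\varphi>0\}\subset\Sigma$ is connected.
\medskip

Suppose that $\Sigma_1$ and $\Sigma_2$ are different components, and consider
$$
F(P,P')=\frac{1-\ip{X(P)}{X(P')}}{\varphi(P)\varphi(P')},\qquad(P,P')\in\Sigma_1\times\Sigma_2 .
$$
If $P$ and $P'$ are at a small distance $d$ in $\An$, then $\varphi$ has a nonpositive minimum inside the segment joining them. Hence $\varphi(P),\varphi(P')=O(d^2)$, and $F\to\infty$ as $d\to0$. Since $X$ is injective, it follows that $F$ attains a minimum $m>0$ at some $(P,P')\in\Sigma_1\times\Sigma_2$. Write $X=X(P)$, $Y=X(P')$ and $G=I+m\,e\otimes e$. The function
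$$
Z=1-\ip X{GY}=\varphi(P)\varphi(P')(F-m)
$$
has a zero minimum at this point.

If $P\in\partial\Sigma$, then by \eqref{eq:eta} the outward derivative of $Z$ in $P$ is $(\ip Yo-k)/s\geq0$. At a minimum it cannot be positive, so it vanishes and $P'\in\partial\Sigma$. The same applies with $P$ and $P'$ exchanged. Thus $(P,P')$ is always a critical point, and the two points are both interior or both on the boundary. In particular
$$
GY=X+aN(P),\qquad GX=Y+a'N(P')
$$
for some $a,a'\in\R$.

The map $X\mapsto\hat X=\varphi^{-1}(1,X-\varphi e)$ takes the hemisphere $\{\varphi>0\}$ conformally, with factor $1/\varphi$, onto the unit hyperboloid in Minkowski space $\R\oplus e^\perp$. The Lorentz product of $\hat X$ and $\hat Y$ is $-1-F$. At our critical point, therefore, both tangent planes of $\Sigma$ are mapped onto the orthogonal complement of $\hat X$ and $\hat Y$. Multiplying these two maps by $\varphi(P)$ and $\varphi(P')$, we identify $T_P\Sigma$ isometrically with $T_{P'}\Sigma$, and the mixed second derivative of $Z$ in the directions $\tau,\tau'$ becomes $-\ip\tau{\tau'}$. Hence the Hessian of $Z$ is
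\begin{equation}
\label{eq:hess}
|\tau-\tau'|^2-a\,\mathrm{II}_P(\tau,\tau)-a'\,\mathrm{II}_{P'}(\tau',\tau').
\end{equation}
In the interior case this form is nonnegative. In the boundary case it is nonnegative when $\tau$ and $\tau'$ point inward; moreover $\ip{\eta(P)}{G\eta(P')}=1$ by \eqref{eq:eta}, so the two conormals are identified with each other.

In both cases the restriction of \eqref{eq:hess} to $\tau=\tau'$ is nonnegative and has trace zero, so it vanishes. Then \eqref{eq:hess} has a local minimum at $(\tau,\tau)$ for an open set of $\tau$, and differentiation gives $a\,\mathrm{II}_P=a'\,\mathrm{II}_{P'}=0$. As $\Psi>0$, we get $a=a'=0$. Thus $G^2X=X$, which contradicts $m>0$ and $\varphi(P)>0$. This proves the Claim.

Suppose now that $N_0$ vanishes at an interior point $P$, and take $e=N(P)$. Then $\varphi$ has a nondegenerate saddle at $P$, with value $0$. By the Claim for $e$ and $-e$, there are two closed curves through $P$, lying otherwise in $\{\varphi>0\}$ and $\{\varphi<0\}$ respectively, which cross exactly once. This cannot happen on an annulus. Finally, on the boundary $N_0=0$ and $\partial_\eta N_0=\Psi\ip\eta o=-s\Psi$, which determines the sign.
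\end{proof}

\begin{proposition}
\label{prop:area}
If $R<\pi/2$ and the annulus is embedded, then \eqref{eq:area} holds.
\end{proposition}

\begin{proof}
From \eqref{eq:lap} and $|\nabla X_0|^2=1-X_0^2-N_0^2$ we obtain
$$
\Delta_\Sigma\log(1+X_0)=-1+\frac{N_0^2}{(1+X_0)^2}.
$$
On the boundary $X_0=k$ and $\partial_\eta X_0=-s$. Since $X_0>0$ and $0\leq N_0\leq1$, integration gives
\begin{equation}
\label{eq:W}
|\Sigma|-\tan(R/2)|\partial\Sigma|=\int_\Sigma\frac{N_0^2}{(1+X_0)^2}\leq\int_\Sigma\frac{N_0}{(1-X_0^2)^{3/2}} .
\end{equation}
By Proposition \ref{prop:radial} the annulus avoids $o$. The last integrand is the absolute Jacobian of the radial projection $\Theta=(X-X_0o)/\sqrt{1-X_0^2}$ to the unit sphere of $o^\perp$. This Jacobian has no interior zero, and $\Theta=\gamma_\pm$ on the boundary. So $\mathbf t=\Theta_y/|\Theta_y|$ is defined on all of $\An$. The pullback of the area form by $\Theta$ is $\pm d\ip{d\mathbf t}{\Theta\times\mathbf t}$. By Stokes' theorem and Lemma \ref{lem:convex}, the right side of \eqref{eq:W} is at most $\ell_-^*+\ell_+^*<4\pi$.
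\end{proof}

\section{Spectral Theory of a Simple Boundary Curve}
\label{sec:curve}

In this section $\gamma$ is one of the curves $\gamma_\pm$, assumed simple, and $\rho=e^\omega$ is a function of $y$ alone. We write $\sigma_1,\sigma_2,\sigma_3$ for the Pauli matrices and $\C^+$ for the open upper half-plane.

For $\lambda\in\C$, let $A,B$ be any traceless $2\times2$ matrices with
\begin{equation}
\label{eq:AB}
A^2=B^2=I,\qquad AB+BA=\lambda I,
\end{equation}
and put $K=[A,B]$. Then
\begin{equation}
\label{eq:table}
\begin{gathered}
AK=-KA=2B-\lambda A,\qquad BK=-KB=\lambda B-2A,\\
K^2=(\lambda^2-4)I .
\end{gathered}
\end{equation}
If $\lambda\neq\pm2$, the matrices $I,A,B,K$ are linearly independent. Consider the system
\begin{equation}
\label{eq:sys}
\xi_y=\tfrac i2\,(\rho^{-1}A+\rho B)\,\xi .
\end{equation}
By \eqref{eq:AB} and \eqref{eq:table}, its monodromy matrix from $y$ to $y+L$ has the form
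\begin{equation}
\label{eq:M}
M=D(\lambda)I+i(aA+bB)+cK,
\end{equation}
where $D(\lambda)$, $a(y,\lambda)$, $b(y,\lambda)$, $c(y,\lambda)$ are entire in $\lambda$, real for real $\lambda$, and \emph{do not depend on the choice of $A$ and $B$}. We use four choices.

\smallskip
(a) At $\lambda=\pm2$ take $B=\pm A$. This gives $D(\pm2)=\cos\frac12(\ell\pm\ell^*)$.

\smallskip
(b) At $\lambda=0$ take $A=\sigma_1$, $B=\sigma_3$. Then \eqref{eq:sys} is the lift to $SU(2)$ of the Frenet equations of $\gamma$. The frame of a simple closed spherical curve is a noncontractible loop in $SO(3)$, so $M=-I$. Thus $D(0)=-1$, and $D^2-1=-\det(M-DI)$ vanishes at least to second order at $0$.

\smallskip
(c) For any $\lambda$ take $A=\sigma_1$, $B=\bigl(\begin{smallmatrix}1&0\\\lambda&-1\end{smallmatrix}\bigr)$. Then $\psi=\rho^{1/2}\xi_1$ solves a Hill equation $\psi_{yy}+(q+\lambda/4)\psi=0$ with a smooth complex potential $q$. The change of variables from $\xi$ to $(\psi,\psi_y)$ is lower triangular, periodic, and independent of $\lambda$. Put $\kappa=\sqrt\lambda$ and $\mathcal E=e^{L|\im\kappa|/2}$. The standard Volterra estimates give, as $\lambda\to\infty$,
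\begin{equation}
\label{eq:hill}
D=\cos(L\kappa/2)+O(\mathcal E/\kappa),\qquad
M=\begin{pmatrix}O(\mathcal E)&O(\mathcal E/\kappa)\\O(\kappa\mathcal E)&O(\mathcal E)\end{pmatrix}.
\end{equation}
Here $M_{12}=ia-2c$, $M_{11}-D=ib+\lambda c$ and $M_{21}=ia+i\lambda b+2c$. Solving for $a,b,c$, we find
\begin{equation}
\label{eq:abc}
a=O(\mathcal E/\kappa),\qquad b=O(\mathcal E),\qquad c=O(\mathcal E/\kappa^2).
\end{equation}

\smallskip
(d) For $\lambda=2\cosh2\tau$, $\tau\geq0$, take
$A=i\bigl(\begin{smallmatrix}0&e^\tau\\-e^{-\tau}&0\end{smallmatrix}\bigr)$,
$B=i\bigl(\begin{smallmatrix}0&e^{-\tau}\\-e^{\tau}&0\end{smallmatrix}\bigr)$.
The system is then real:
\begin{equation}
\label{eq:real}
(\xi_1)_y=-\cosh(\omega-\tau)\,\xi_2,\qquad(\xi_2)_y=\cosh(\omega+\tau)\,\xi_1 .
\end{equation}
Let $\vartheta(\lambda)$ be its rotation number, that is, the mean increase per period of the polar angle of a real solution. It is continuous in $\lambda\geq2$. If $|D|\geq1$ then $\vartheta\in\pi\Z$, and if $|D|<1$ then $M$ is conjugate in $SL_2(\R)$ to the rotation through $\vartheta$. We have
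\begin{equation}
\label{eq:rotnum}
\vartheta(2)=\tfrac12(\ell+\ell^*)\in(\pi,2\pi),\qquad
\vartheta(\lambda)=L\kappa/2+O(1/\kappa)\ \text{ as }\lambda\to+\infty .
\end{equation}
The first statement follows from Lemma \ref{lem:convex}. For the second, let $r^4=\cosh(\omega+\tau)/\cosh(\omega-\tau)$. The polar angle $\phi$ of $(r\xi_1,r^{-1}\xi_2)$ satisfies
$$
\phi_y=\tfrac12(\lambda+2\cosh2\omega)^{1/2}-(\log r)_y\sin2\phi .
$$
As $(\log r)_y$ is bounded in $C^1$ uniformly in $\tau$, an integration by parts shows that the last term contributes $O(1/\kappa)$ over a period.

\smallskip
We now show that $D$ has the same structure as the discriminant of a self-adjoint Hill operator (cf.\ \cite{MO}).

\begin{proposition}[Reality of the spectrum]
\label{prop:spec}
\mbox{}
\begin{enumerate}[\rm(i)]
\item The set $D^{-1}([-1,1])$ is real. It is the union of a sequence of compact intervals, called bands, each mapped monotonically onto $[-1,1]$. The first band starts at a point $\lambda_0$. Consecutive bands either touch at a double zero of $D^2-1$, called a closed gap, or are separated by an open gap. All other zeros of $D^2-1$ are simple.
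\item There is a function $p$, holomorphic in $\C^+$ and continuous up to $\R$, with $\cos p=D$, $\im p>0$ in $\C^+$, and $p(\lambda_0)=0$. On each band $p$ is real and increases by $\pi$. On each open gap, and on $(-\infty,\lambda_0]$, $\re p$ is constant.
\item We have $\lambda_0\leq-2$ and
$$
p(-2)=\tfrac12|\ell-\ell^*|,\qquad p(0)=\pi,\qquad p(2)=\tfrac12(\ell+\ell^*).
$$
The closure of every open gap lies in $(2,\infty)$, and $\re p\geq2\pi$ there.
\item $\vartheta=\re p$ on $[2,\infty)$, and $a=b=c=0$ at every closed gap.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $t\in(-1,1)$ and let $\Lambda_n=(2\pi n/L)^2$. For large $n$ we have $|\cos(L\kappa/2)-t|\geq\delta(t)\,\mathcal E$ on $|\lambda|=\Lambda_n$, with $\delta(t)>0$. By \eqref{eq:hill} and Rouch\'e's theorem, $D=t$ has exactly $n$ roots in $|\lambda|<\Lambda_n$, counted with multiplicity.

We exhibit $n$ distinct real roots. Let $\lambda^*>2$ be the first point where $\vartheta=2\pi$; then $D(\lambda^*)=1$. Since $D(-\infty)=+\infty$ and $D(0)=-1$, there is a root in $(-\infty,0)$ and a root in $(0,\lambda^*)$. By \eqref{eq:rotnum}, on $(\lambda^*,\Lambda_n)$ the function $\vartheta$ takes each of the $n-2$ values in $(2\pi,n\pi)$ whose cosine is $t$. So all roots of $D=t$ are real and simple, and each of the intervals $(-\infty,0)$, $(0,\lambda^*)$ contains exactly one.

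At a zero of $D^2-1$ of order $j$, the set $D^{-1}((-1,1))$ contains $j$ arcs issuing at equal angles. These arcs are real, so the zero is real and $j\leq2$. This gives (i). For (ii), let $e^{ip}$ be the eigenvalue of $M$ in the unit disk. The function $p$ increases along the bands because $\im p>0$ above them.

By (b) and the count of roots, the first band is $[\lambda_0,0]$ and the second starts at $0$. By (a) and Lemma \ref{lem:convex}, $D(-2)\in(-1,1]$ and $D(2)\in(-1,1)$. Hence $-2$ lies in the first band, and $2$, being less than $\lambda^*$, lies in the interior of the second. Now (iii) follows from (a) and Lemma \ref{lem:convex}.

On the part of the second band to the right of $2$ we have $\vartheta=p$. Across each later band $\vartheta$ changes by $\pm\pi$, and on the gaps it is constant. If it ever decreased, we would have $\vartheta\leq\re p-2\pi$ from then on. But $\vartheta(\Lambda_n)=n\pi+o(1)$, whereas $\re p(\Lambda_n)\leq(n+\frac12)\pi$ because $D$ has only $n$ zeros below $\Lambda_n$. So $\vartheta=\re p$.

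Inside a band, the off-diagonal entries of the monodromy of \eqref{eq:real} have the signs of $-\sin\vartheta$ and $\sin\vartheta$. They therefore change sign at a closed gap in $(2,\infty)$, and $M=\pm I$ there. The closed gap at $0$ was treated in (b).
\end{proof}

\section{The B\"acklund Reflections}
\label{sec:refl}

In Sections \ref{sec:refl}--\ref{sec:pf2} we assume that $k>0$ and that both boundary curves are simple. The equation in \eqref{eq:bvp} is the compatibility condition of the Lax system
\begin{equation}
\label{eq:lax}
\begin{aligned}
\xi_x&=\frac12\begin{pmatrix}-i\omega_y&\rho^{-1}-sz^{-1}\rho\\ sz\rho-\rho^{-1}&i\omega_y\end{pmatrix}\xi,\\
\xi_y&=\frac i2\begin{pmatrix}\omega_x&\rho^{-1}+sz^{-1}\rho\\ sz\rho+\rho^{-1}&-\omega_x\end{pmatrix}\xi,
\qquad z\in\C\setminus\{0\}.
\end{aligned}
\end{equation}
Let $\cS_z$ be its two-dimensional space of solutions on $[0,T]\times\R$. By the boundary condition in \eqref{eq:bvp}, on $x=x_\pm$ the second equation has the form \eqref{eq:sys}, with
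\begin{equation}
\label{eq:K}
\begin{gathered}
A=\sigma_1,\qquad B_\pm=\begin{pmatrix}\pm k&sz^{-1}\\sz&\mp k\end{pmatrix},\qquad\lambda=s(z+z^{-1}),\\
K_\pm(z)=\begin{pmatrix}s(z-z^{-1})&\mp2k\\\pm2k&-s(z-z^{-1})\end{pmatrix}.
\end{gathered}
\end{equation}
The translation $y\mapsto y+L$ acts on $\cS_z$ with trace $2D(\lambda)$. So the two boundary curves have the same functions $D$ and $p$.

Let $\xi\in\cS_{\bar z}$. Complex conjugation changes the sign of the coefficient matrix in \eqref{eq:sys}, and $K_\pm$ anticommutes with that matrix. Hence $K_\pm(z)\bar\xi$ solves the second equation of \eqref{eq:lax}, with parameter $z$, along $x=x_\pm$.

\begin{definition}
The \emph{B\"acklund reflection} in the boundary $x=x_\pm$ is the antilinear map $\cR_\pm:\cS_{\bar z}\to\cS_z$ determined by
$$
(\cR_\pm\xi)(x_\pm,y)=K_\pm(z)\,\overline{\xi(x_\pm,y)} .
$$
\end{definition}

These maps are the counterparts of the map $\psi\mapsto\psi^\#$ in \cite[Section 4]{DP}. They commute with the translation by $L$, and $\cR_\pm\cR_\pm=\lambda^2-4$ on $\cS_z$. Their normalized product
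$$
S=(\lambda^2-4)^{-1}\cR_+\cR_-:\cS_z\to\cS_z
$$
is linear, and $S\cR_-=\cR_+$. If $\Phi(z)$ is the transfer matrix of \eqref{eq:lax} from $(0,0)$ to $(T,0)$, then in terms of values at $(0,0)$,
\begin{equation}
\label{eq:S}
S=(\lambda^2-4)^{-1}\,\Phi(z)^{-1}K_+(z)\,\overline{\Phi(\bar z)}\,K_-(z),\qquad\det S=1 .
\end{equation}

We identify $\{|z|>1,\ \im z>0\}$ with $\C^+$ by means of $\lambda$. The upper unit semicircle then corresponds to $[-2s,2s]\subset(-2,2)$. For $\lambda\in\C^+$ let $\xi^+,\xi^-\in\cS_z$ be Floquet solutions with multipliers $e^{ip},e^{-ip}$. Since $S$ commutes with the translation,
$$
S\xi^+=e^{-H(\lambda)}\xi^+
$$
for a holomorphic function $H$ on $\C^+$. If $\tilde\xi\in\cS_{\bar z}$ is a Floquet solution with multiplier $\overline{e^{ip}}$, then $S\cR_-=\cR_+$ gives
\begin{equation}
\label{eq:b}
\cR_\pm\tilde\xi=b_\pm\,\xi^+,\qquad e^H=b_-/b_+ .
\end{equation}
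This remains valid at real $\lambda\neq\pm2$ with $D^2\neq1$. Let $(\alpha_j,\beta_j)$ be the open gaps, and set
$$
E=(-\infty,\lambda_0]\cup[-2s,2s]\cup\bigcup_j\,[\alpha_j,\beta_j].
$$

\begin{proposition}[Boundary values of $H$]
\label{prop:H}
\mbox{}
\begin{enumerate}[\rm(i)]
\item Near an endpoint $\lambda_*$ of $E$, the function $H$ is holomorphic in $(\lambda-\lambda_*)^{1/2}$. It continues holomorphically across all other real points except $\pm2$. On $E$ we have $\re H=0$, and on $\R\setminus E$ the function $e^H$ is real.
\item $e^H$ has a simple zero at $2$. At $-2$ it has order $\epsilon\in\{0,\pm1\}$, with $\epsilon=0$ if $\lambda_0=-2$, and
\begin{equation}
\label{eq:res}
p(2)+\epsilon\,p(-2)=\tfrac12(\ell_-+\ell_+).
\end{equation}
\item $e^{H(\alpha_j)}=e^{H(\beta_j)}$ for every open gap.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) With $M$ the monodromy at $(0,0)$ we have
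$$
e^{-H}=\frac{\tr(SM)-e^{-ip}\tr S}{2i\sin p}.
$$
So $e^H$ is meromorphic in the stated local variable near each real point. Away from $\pm2$ both eigenvalues $e^{\pm H}$ of $S$ are locally bounded, and $H$ is holomorphic in that variable.

For $|z|=1$ the coefficients in \eqref{eq:lax} are skew-Hermitian and $K_\pm/\sqrt{4-\lambda^2}$ is unitary. So $S$ is unitary and $\re H=0$ on $[-2s,2s]$. At all other real $\lambda$ the parameter $z$ is real. Where $|D|>1$ we may take $\tilde\xi=\xi^+$ in \eqref{eq:b}, and then $|b_\pm|^2=\lambda^2-4$, so that $|e^H|=1$. In particular, if $\lambda_0=-2$, then $e^H$ has neither a zero nor a pole there. Where $|D|<1$ we may take $\tilde\xi=\xi^-$, and we get
\begin{equation}
\label{eq:krein}
e^H=\frac{\det(\xi^-,\cR_-\xi^-)}{\det(\xi^-,\cR_+\xi^-)} .
\end{equation}
These determinants are constant on the strip. Evaluated on the corresponding boundary they have the form $\det(\xi,K_\pm\bar\xi)$, which is real by \eqref{eq:K}.

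(ii) Near $\lambda=2$, and near $\lambda=-2$ if $\lambda_0<-2$, choose $\xi^\pm(z)$ holomorphic and nonzero in a full neighborhood, and take $\tilde\xi=\xi^-(\bar z)$. Each reflection exchanges the two Floquet lines, and its square $\lambda^2-4$ has a simple zero. So $b_\pm$ has a simple zero if $\xi^-$ lies in the kernel of $\cR_\pm$, and is nonzero otherwise.

At $\lambda=2$ we have $sz=1+k$, and the kernel of $K_\pm$ is spanned by $(1,\pm1)^T$. This is an eigenvector of both $A$ and $B_\pm$, with eigenvalue $\pm1$. Thus the kernel of $\cR_\pm$ has multiplier $e^{\pm i(\ell_\pm+\ell_\pm^*)/2}=e^{\pm ip(2)}$. So $b_-$ vanishes and $b_+$ does not.

At $\lambda=-2$ we have $sz=-1-k$, and the kernel is spanned by $(1,\mp1)^T$, on which $A=\mp1$ and $B_\pm=\pm1$. The multiplier is now $e^{\pm i\epsilon_\pm p(-2)}$, where $\epsilon_\pm=\sgn(\ell_\pm-\ell_\pm^*)$. Thus $b_-$ vanishes exactly when $\epsilon_-=1$, and $b_+$ exactly when $\epsilon_+=-1$. It follows that $\epsilon=\frac12(\epsilon_-+\epsilon_+)$. This also holds if $\lambda_0=-2$, since then $\ell_\pm=\ell_\pm^*$. Formula \eqref{eq:res} follows by applying Proposition \ref{prop:spec}(iii) to both curves.

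(iii) Let $\lambda>2$. The pair $(\sigma_1,B_\pm)$ and the pair in (d) generate the full matrix algebra, with the same multiplication table. So they are conjugate by a matrix $C_\pm\in SL_2(\C)$, unique up to sign, which we choose continuously in $\lambda\in(2,\infty)$. The substitution $\xi=C_\pm\zeta$ turns \eqref{eq:sys} into the real system \eqref{eq:real}.

The antilinear map $\xi\mapsto K_\pm\bar\xi$ commutes with $iA$ and $iB_\pm$, and these matrices are real in the new variables. Hence it takes the form $\zeta\mapsto d_\pm\bar\zeta$ with a scalar $d_\pm(\lambda)$, and $d_\pm^2=\det K_\pm=4-\lambda^2$. By continuity $d_-/d_+=\pm1$ is constant on $(2,\infty)$.

Inside a band, $\xi^-$ has multiplier $e^{-i\vartheta}$ by Proposition \ref{prop:spec}(iv). The corresponding $\zeta$ is therefore a multiple of $g(1,i)^T$ with $g\in SL_2(\R)$, and $\det(\zeta,\bar\zeta)$ is a negative multiple of $i$. This is true on both boundaries. Since $\det(\xi,K_\pm\bar\xi)=d_\pm\det(\zeta,\bar\zeta)$, formula \eqref{eq:krein} shows that $e^H$ has the same sign on all the bands in $(2,\infty)$. As $|e^H|=1$ at $\alpha_j$ and $\beta_j$, (iii) follows.
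\end{proof}

\begin{proposition}[Behavior at infinity]
\label{prop:inf}
There are only finitely many open gaps. For large $\lambda$ in the closed upper half-plane, with $\kappa=\sqrt\lambda$ in the first quadrant, there are convergent expansions
\begin{equation}
\label{eq:exp}
p=\frac{L\kappa}2+\frac{p_1}\kappa+O(\kappa^{-3}),\qquad
H=i\pi n_0+T\kappa+\frac{H_1}\kappa+O(\kappa^{-3}),
\end{equation}
where $n_0\in\Z$, the coefficients $p_1,H_1$ are real, and
\begin{equation}
\label{eq:coef}
2Tp_1-LH_1=2|\Sigma|+2k(\ell_-+\ell_+).
\end{equation}
\end{proposition}

\begin{proof}
Put $\psi=\rho^{1/2}\xi_1$ and $Q=\omega_{ww}+\omega_w^2$. The system \eqref{eq:lax} gives
\begin{equation}
\label{eq:scalar}
\begin{aligned}
\xi_2&=2\rho^{1/2}(\psi_w-\omega_w\psi),&\psi_{ww}&=(Q+\tfrac14sz)\psi,\\
\psi_{\bar w}&=-sz^{-1}\rho^2(\psi_w-\omega_w\psi),\quad&\psi_{w\bar w}&=-\tfrac14s^2\rho^2\psi+\omega_w\psi_{\bar w},
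\end{aligned}
\end{equation}
where $sz=\kappa^2+O(\kappa^{-2})$. In the variables $(\psi,2\psi_w/\kappa)$, the equation in $x$ has coefficient matrix $\frac\kappa2\sigma_1+O(1/\kappa)$, and $K_\pm$ becomes $\lambda(\sigma_3+O(1/\kappa))$. By \eqref{eq:S},
$$
\tr S=2\cosh\kappa T+O\big(e^{T|\re\kappa|}/\kappa\big).
$$
Thus $\tr S\to\infty$ as $\lambda\to+\infty$. Since $|\tr S|\leq2$ on the open gaps, there are finitely many of them.

For large $|\kappa|$ and a suitable $n_0$, the functions $p$ and $H-i\pi n_0$ are now real for $\kappa>0$ and imaginary for $\kappa\in i\R^+$. By Schwarz reflection they extend to odd holomorphic functions of $\kappa$ near infinity, with real Laurent coefficients. The estimates for $D$ and $\tr S$ show that $\im p$ and $\re H$ are $O(|\kappa|)$. So both functions have at most a simple pole at infinity, and it suffices to compute their coefficients on the ray $\arg\kappa=\pi/4$.

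Let $\arg\kappa=\pi/4$ or $3\pi/4$, and write $\psi_w/\psi=\kappa/2+u$. On a circle $x=\mathrm{const}$, \eqref{eq:scalar} gives the Riccati equation
$$
u_y+i\kappa u=iQ-iu^2+O(1/\kappa),
$$
where the remainder is a quadratic polynomial in $u$ with coefficients $O(1/\kappa)$. On continuous periodic functions $\partial_y+i\kappa$ has an inverse of norm at most $1/\im\kappa$. The contraction principle yields a periodic solution $u=Q/\kappa+O(\kappa^{-2})$, uniformly in $x$. The associated Floquet solution has multiplier of modulus less than one, so on every circle it is a multiple of the same element $\xi_\kappa\in\cS_z$. For the corresponding $\psi_\kappa$, up to errors $O(\kappa^{-2})$,
\begin{equation}
\label{eq:wkb}
\partial_x\log\psi_\kappa=\frac\kappa2+\frac{Q-\frac12s^2\rho^2}\kappa,\qquad
-i\partial_y\log\psi_\kappa=\frac\kappa2+\frac{Q+\frac12s^2\rho^2}\kappa .
\end{equation}
Also $(\xi_\kappa)_2/(\xi_\kappa)_1=\kappa\rho+O(1)$.

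Now let $\arg\kappa=\pi/4$, and take $\xi^+=\xi_\kappa$, $\tilde\xi=\xi_{-\bar\kappa}$ in \eqref{eq:b}. Comparison of first components gives
$$
b_\pm=\lambda\Big(1\pm\frac{2k\rho}\kappa+O(\kappa^{-2})\Big)\,\overline{\psi_{-\bar\kappa}}\big/\psi_\kappa\qquad\text{at }(x_\pm,y).
$$
Together with \eqref{eq:wkb} this proves \eqref{eq:exp}, with
\begin{align*}
p_1&=\int_0^L\big(Q+\tfrac12s^2\rho^2\big)\,dy&&\text{for every }x,\\
H_1&=\int_0^T\big(2\re Q-s^2\rho^2\big)\,dx-2k\big(\rho(0,y)+\rho(T,y)\big)&&\text{for every }y .
\end{align*}
Integrate the real part of the first formula in $x$, and the second formula in $y$. The terms containing $Q$ cancel in $2Tp_1-LH_1$, and $\iint s^2\rho^2\,dx\,dy=|\Sigma|$. This is \eqref{eq:coef}.
\end{proof}

\section{A Sum Rule and the Number of Gaps}
\label{sec:gaps}

Let $\Omega=\C\setminus E$, and extend $h=\re H$ by $h(\bar\lambda)=h(\lambda)$. By Propositions \ref{prop:H} and \ref{prop:inf}, $h$ is harmonic in $\Omega$ apart from the singularities $\log|\lambda-2|$ and $\epsilon\log|\lambda+2|$. It vanishes continuously on $E$, and $\liminf_{\lambda\to\infty}h\geq0$. Its upward normal derivative on $E$ is the real function $iH'$. By Proposition \ref{prop:H}(iii), the flux through an open gap is quantized:
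\begin{equation}
\label{eq:flux}
F_j\equiv\int_{\alpha_j}^{\beta_j}iH'\,d\lambda\in2\pi\Z .
\end{equation}
On this gap $\re p=n_j\pi$, with an integer $n_j\geq2$.

\begin{proposition}[Sum rule]
\label{prop:sum}
$$
|\Sigma|-\tan(R/2)|\partial\Sigma|=2\sum_jn_jF_j+\frac2\pi\int_{-2s}^{2s}p\;iH'\,d\lambda .
$$
\end{proposition}

\begin{proof}
Integrate $pH'$ around a large half-disk in $\C^+$, indented at the poles, and take imaginary parts. The singularities at the endpoints of $E$ are integrable. On $\R\setminus E$ the integrand is real, and on $E$ its imaginary part is $-(\re p)\,iH'$, which vanishes on $(-\infty,\lambda_0]$. By \eqref{eq:res} the indentations contribute $-\frac\pi2(\ell_-+\ell_+)$. By \eqref{eq:exp} and \eqref{eq:coef},
$$
pH'=\frac{LT}4+\frac{|\Sigma|+k(\ell_-+\ell_+)}{2\lambda}+O(\lambda^{-2}),
$$
so the large semicircle contributes $\frac\pi2\big(|\Sigma|+k(\ell_-+\ell_+)\big)$ in the limit. It remains to note that $(1-k)(\ell_-+\ell_+)=\tan(R/2)|\partial\Sigma|$.
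\end{proof}

\begin{lemma}
\label{lem:zero}
If \eqref{eq:area} holds, then $F_j=0$ for every open gap.
\end{lemma}

\begin{proof}
Let $G_\pm$ be the Green function of $\Omega$ with singularity $-\log|\lambda\mp2|$, and let $m_\pm$ be the harmonic measure on $E$ seen from $\pm2$. If $\lambda_0=-2$, set $G_-=0$ and $m_-=0$. By symmetry, the upward normal derivative of $G_\pm$ on $E$ is the density of $\pi m_\pm$. The function $h+G_++\epsilon G_-$ is harmonic in $\Omega$, and is nonnegative by the minimum principle. Therefore
\begin{equation}
\label{eq:lower}
iH'\,d\lambda\geq-\pi\,(dm_++dm_-)\qquad\text{on }E .
\end{equation}
A gap has harmonic measure less than one, so $F_j>-2\pi$. By \eqref{eq:flux}, $F_j\geq0$ for all $j$.

The even extension of $\re p$ is harmonic in $\Omega$ and nonnegative on $E$, and its lower limit at infinity is nonnegative. By the minimum principle again, $\int_{-2s}^{2s}p\,dm_\pm\leq p(\pm2)$. From \eqref{eq:lower}, Proposition \ref{prop:spec}(iii) and Lemma \ref{lem:convex} we get
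$$
\frac2\pi\int_{-2s}^{2s}p\;iH'\,d\lambda\geq-2\big(p(2)+p(-2)\big)=-2\max(\ell_+,\ell_+^*)>-4\pi .
$$
If some $F_j$ were positive, then $2n_jF_j\geq8\pi$, and the right side of the sum rule would exceed $4\pi$. This contradicts \eqref{eq:area}.
\end{proof}

\begin{proposition}
\label{prop:one}
If \eqref{eq:area} holds, there is at most one open gap.
\end{proposition}

\begin{proof}
On an open gap $iH'$ is analytic and not identically zero, and its integral vanishes. So it takes both signs. If there are two open gaps, we can choose points $2<t_1<t_2$ in them with $iH'(t_1)>0$ and $iH'(t_2)<0$. Then $h>0$ just above $t_1$, and $h<0$ just above $t_2$.

By the minimum principle, each component of the open set $\{h<0\}\subset\Omega$ contains a point $t_0\in\{2,-2\}$ where $h=-\infty$. So there is a path from $t_2$ to such a point $t_0$, along which $h<0$ except at $t_2$. Since $h$ is even, we may fold this path into the closed upper half-plane. We then push it off the real axis and remove its loops. The result is a simple arc in $\C^+$ with endpoints $t_0$ and $t_2$.

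This arc and its mirror image bound a Jordan domain $U$ with $U\cap\R=(t_0,t_2)$. As $-2\notin U$, the function $h$ is subharmonic in $U\setminus E$. It is nonpositive on $\partial U$ and zero on $E$, so $h\leq0$ in $U$. But $t_1\in U$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T:area}}
\label{sec:pf2}

\begin{lemma}
\label{lem:ode}
If there is at most one open gap, then there are real constants $c_1,c_2$ such that, along $x=T$,
\begin{equation}
\label{eq:ode}
\omega_{yy}+2\sinh2\omega=c_1e^\omega+c_2e^{-\omega}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi=(\lambda-\lambda_0)(\lambda-\alpha_1)(\lambda-\beta_1)$ if there is an open gap, and $\Pi=(\lambda-\lambda_0)\lambda^2$ otherwise. Then $D^2-1=f^2\Pi$, where $f$ is entire and has only simple zeros, all at closed gaps. By Proposition \ref{prop:spec}(iv), the quotients $\hat a=a/f$, $\hat b=b/f$, $\hat c=c/f$ of the coefficients in \eqref{eq:M} are entire.

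On the circles $L|\kappa|/2=(n+\frac12)\pi$, with $n$ large, \eqref{eq:hill} gives $|f|\geq\delta\,\mathcal E|\kappa|^{-3}$ for some $\delta>0$. By \eqref{eq:abc} and Cauchy's estimates,
$$
\hat a=a_1(y)\lambda+a_0(y),\qquad\hat b=b_1(y)\lambda+b_0(y),\qquad\hat c=\hat c(y).
$$
The identity $(M-DI)^2=(D^2-1)I$ reads
$$
-(\hat a^2+\hat b^2+\lambda\hat a\hat b)+(\lambda^2-4)\hat c^2=\Pi,
$$
and hence $a_1b_1=-1$. By \eqref{eq:table}, the equation $M_y=\frac i2[\rho^{-1}A+\rho B,M]$ reads
$$
\hat a_y=-(\lambda\rho^{-1}+2\rho)\hat c,\qquad\hat b_y=(\lambda\rho+2\rho^{-1})\hat c,\qquad2\hat c_y=\rho\hat a-\rho^{-1}\hat b .
$$
The coefficient of $\lambda$ in the third equation gives $a_1=\nu\rho^{-1}$ and $b_1=\nu\rho$, where $\nu^2=-1$. The first equation now gives $\hat c=\nu\omega_y$. From the constant terms of the first two equations, $a_0+2\nu\rho$ and $b_0+2\nu\rho^{-1}$ are independent of $y$. Substitute in $2\hat c_y=\rho a_0-\rho^{-1}b_0$, divide by $2\nu$, and take real parts. The result is \eqref{eq:ode}.
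\end{proof}

\begin{proof}[Proof of Theorem \ref{T:area}]
The difference of two solutions of the equation in \eqref{eq:bvp} satisfies a linear equation $\Delta v=Vv$ with bounded $V$. By unique continuation from Cauchy data, a solution of \eqref{eq:bvp} is therefore determined by its values on $x=T$. If these values are constant, then $\omega$ is invariant under translations in $y$, and Lemma \ref{lem:rot} applies. We suppose that they are not constant and derive a contradiction.

\step{Step 1 (Two planes of symmetry).}
By Proposition \ref{prop:one} and Lemma \ref{lem:ode}, $\omega(T,\cdot)$ solves \eqref{eq:ode}. So its critical points are isolated, it is even about each of them, and they are equally spaced. They are the vertices of the simple closed curve $\gamma_+$. By the four-vertex theorem, which carries over to the sphere by stereographic projection, there are at least four in a period. Let $y_0<y_1$ be consecutive critical points, so that $0<2(y_1-y_0)<L$.

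By the uniqueness just noted, $\omega(x,2y_i-y)=\omega(x,y)$ on all of $\An$. Bonnet's theorem gives
$$
X(x,2y_i-y)=\Gamma_iX(x,y),\qquad i=0,1,
$$
where $\Gamma_i$ is the reflection of $\R^4$ along the unit vector $v_i$ in the direction of $X_y(T,y_i)$. Note that $v_i\perp o$. The vectors $v_0$ and $v_1$ are not parallel, for otherwise $\gamma_+$ would have period $2(y_1-y_0)$.

\step{Step 2 (A quadratic form on odd functions).}
Define
$$
\mathcal I(f)=\iint_\An\big(f_x^2+f_y^2-2s^2\rho^2f^2\big)\,dx\,dy-k\int_{\partial\An}\rho f^2\,dy,
$$
where the last integral is the sum of the integrals over the two boundary circles. By \eqref{eq:eta} and \eqref{eq:lap}, with $\partial_n=\pm\partial_x$ on $x=x_\pm$,
\begin{equation}
\label{eq:X}
\Delta X+2s^2\rho^2X=0,\qquad\partial_nX=\rho(kX-o).
\end{equation}
Let $\varphi=\ip X{v_i}$. It vanishes on the segments $y=y_i$ and $y=y_i+L/2$. There $X_y$ is a nonzero multiple of $v_i$, so $\varphi_y\neq0$, and $\varphi_y>0$ on the first segment. By Lemma \ref{lem:convex}, $\varphi>0$ on both boundary arcs $y_i<y<y_i+L/2$. Since $X_0>0$, the quotient $\varphi/X_0$ obeys the maximum principle, and $\varphi>0$ everywhere between the two segments.

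A smooth function $f$ on $\An$ which is odd about $y_i$ can therefore be written as $f=\varphi u$ with $u$ smooth. By \eqref{eq:X} and an integration by parts,
\begin{equation}
\label{eq:pos}
\mathcal I(f)=\iint_\An\varphi^2(u_x^2+u_y^2)\,dx\,dy\geq0,
\end{equation}
with equality only if $f$ is a constant multiple of $\varphi$.

\step{Step 3 (Conclusion).}
Consider the quadratic form $\mathcal Q(e)=\mathcal I(\ip{X_y}e)$ on $\R^4$. It is invariant under $\Gamma_0$ and $\Gamma_1$. Differentiating \eqref{eq:X}, we get
\begin{equation}
\label{eq:Xy}
\begin{aligned}
\Delta X_y+2s^2\rho^2X_y&=-4s^2\rho^2\omega_yX&&\text{in }\An,\\
\partial_nX_y-k\rho X_y&=\rho_y(kX-o)&&\text{on }\partial\An .
\end{aligned}
\end{equation}
Both right sides are orthogonal to $X_y$, and so $\mathcal Q$ has trace zero.

If $e\perp v_i$ and $e\neq0$, then $\ip{X_y}e$ is odd about $y_i$, and $\mathcal Q(e)\geq0$ by \eqref{eq:pos}. In the case of equality, $\ip{X_y}e$ is a multiple of $\varphi$, and \eqref{eq:Xy} gives $\omega_y\ip Xe\equiv0$. As $\Psi>0$, the function $\ip Xe$ does not vanish on any open set. So $\omega_y\equiv0$, contrary to our assumption.

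Thus $\mathcal Q$ is positive definite on $v_i^\perp$. Being traceless and invariant under $\Gamma_i$, it has exactly one negative eigenvalue, with eigenvector $v_i$. This holds for $i=0$ and for $i=1$, so $v_0$ and $v_1$ are parallel. This contradicts Step 1.
\end{proof}

\section{Proof of Theorem \ref{T:main}}
\label{sec:pf1}

The interior computation in the following lemma is that of Brendle \cite{Br} (see also \cite{AL}). Proposition \ref{prop:radial} and the sign of $k$ take care of the boundary.

\begin{lemma}
\label{lem:two}
If $R>\pi/2$ and the annulus is embedded, then for all $P,P'\in\Sigma$,
\begin{equation}
\label{eq:ball}
\ip{N(P)}{X(P')}\leq\Psi(P)\big(1-\ip{X(P)}{X(P')}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $P\neq P'$ let $J(P,P')$ be the left side of \eqref{eq:ball} divided by the right side. It is continuous because $X$ is injective, and its upper limit at the diagonal is at most $1$. Suppose that $\alpha=\sup J>1$. For small $\delta>0$, the function $Je^{\delta x(P)^2}$ attains its supremum $\alpha_\delta\geq\alpha$ at a point $(P,P')$ off the diagonal. Write $X=X(P)$, $N=N(P)$, $Y=X(P')$, and set
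$$
\mu=\alpha_\delta e^{-\delta x^2}\Psi,\qquad d=1-\ip XY,\qquad Z=\mu(P)\,d-\ip NY .
$$
Then $Z$ has a zero minimum at this point, and $\mu/\Psi\geq\frac12(1+\alpha)>1$ if $\delta$ is small.

Suppose that $P\in\partial\Sigma$. By \eqref{eq:bvp}, $\partial_\eta\log\Psi=-2k/s$. By \eqref{eq:eta} and $\ip Yo\geq k$, we have $\ip\eta Y\leq-kd/s$. Hence the outward derivative of $Z$ in $P$ is
$$
d\,\partial_\eta\mu-(\mu+\Psi)\ip\eta Y\geq d\Big(-\frac ks(\mu-\Psi)-C\delta\mu\Big),
$$
with $C$ independent of $\delta$. Since $k<0$, this is positive for small $\delta$, which is impossible at a minimum. So $P$ is an interior point.

Put $W=\mu X+N$. The equation $Z=0$ says that $\ip WY=\mu=\ip WX$. If $P'\in\partial\Sigma$, the outward derivative of $Z$ in $P'$ is
$$
-\ip W{kY-o}/s=\big(\mu(X_0-k)+N_0\big)/s .
$$
This is positive by Proposition \ref{prop:radial}. So $P'$ is an interior point as well.

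Let $\tau_1,\tau_2$ be the unit principal directions at $P$, with curvatures $\Psi_1=-\Psi$ and $\Psi_2=\Psi$. Write $Y_i=\ip Y{\tau_i}$ and $\mu_i=\partial_{\tau_i}\mu$. The vanishing of the first derivatives of $Z$ means that
$$
d\,\mu_i=(\mu-\Psi_i)Y_i,\qquad W\perp T_{P'}\Sigma .
$$
The reflection of $\R^4$ which exchanges $X$ and $Y$ fixes $W$. It therefore takes $\tau_1,\tau_2$ to an orthonormal basis $\tau_i'=\tau_i+Y_i(X-Y)/d$ of $T_{P'}\Sigma$. Using \eqref{eq:lap}, we find for the Laplacians in the two variables and for the mixed derivatives
\begin{align*}
\Delta_PZ&=d\big(\Delta_\Sigma\mu+(2\Psi^2-2)\mu\big)-2\sum_i\mu_iY_i+2\mu,\qquad\Delta_{P'}Z=2\mu,\\
\partial_{\tau_i}\partial_{\tau_i'}Z&=-\mu_iY_i-(\mu-\Psi_i)(1-Y_i^2/d)=-(\mu-\Psi_i).
\end{align*}
The sum of the second derivatives of $Z$ in the two directions $(\tau_i,\tau_i')$ is nonnegative. Since $0<\mu-\Psi_i<2\mu$, this gives
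\begin{align*}
0&\leq\Delta_\Sigma\mu+(2\Psi^2-2)\mu-2\sum_i\frac{\mu_i^2}{\mu-\Psi_i}\\
&\leq\mu\big(\Delta_\Sigma\log\mu+2\Psi^2-2\big)=-\delta\mu\,\Delta_\Sigma(x^2)<0,
\end{align*}
where the equality comes from \eqref{eq:lap}. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
For $R<\pi/2$, combine Proposition \ref{prop:area} with Theorem \ref{T:area}.

For $R=\pi/2$, reflection in the totally geodesic sphere $\partial B_R$ extends the annulus to a smooth embedded minimal torus in $\Sp^3$. By \cite{Br}, every such torus is congruent to the Clifford torus. So $\Psi$, and hence $\omega$, is constant, and Lemma \ref{lem:rot} applies.

For $R>\pi/2$, fix an interior point $P$, and let $P'=P'(t)$ move along the unit speed geodesic of $\Sigma$ which leaves $P$ in the direction $\tau_2$. The right side of \eqref{eq:ball} minus the left side is then $-\frac16(\partial_{\tau_2}\Psi)(P)\,t^3+O(t^4)$. By Lemma \ref{lem:two} this is nonnegative for both signs of $t$, so $\partial_{\tau_2}\Psi(P)=0$. Thus $\omega_y\equiv0$, and the annulus is rotational by Lemma \ref{lem:rot}.
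\end{proof}

\end{document}
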